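\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}

\title[Einstein manifolds with an upper curvature bound]{On Einstein Manifolds with Sectional Curvature at Most Five Thirds of Its Average}
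\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Einstein form of a conjecture of Gu and Xu asserts that a compact Einstein
manifold whose normalized scalar curvature satisfies $R_0>\frac35K_{\max}$ is a
spherical space form. We prove this in every dimension. More precisely, a complete
Einstein manifold with $R_0>0$ and $R_0\ge\frac35K_{\max}$ has constant curvature
or is homothetic to the Cayley plane. As an application, the same conclusion holds
for complete $n$-manifolds with harmonic curvature, $K\le1$ and
$\Ric\ge\frac35(n-1)g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a connected Riemannian manifold with $n\ge4$. We write $K$ for the
sectional curvature, $K_{\max}$ for its maximum at a point, and $R_0$ for its average
at that point, which is the scalar curvature divided by $n(n-1)$. The metric is
Einstein when $\Ric=(n-1)R_0\,g$, and then $R_0$ is constant. A basic rigidity
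question asks how far $K_{\max}$ must exceed $R_0$ on a positive Einstein manifold
that is not a space form.

On the complex, quaternionic and octonionic projective spaces one has
\begin{equation}\label{eq:models}
\frac{R_0}{K_{\max}}=\frac{n+3d-4}{4(n-1)},\qquad d=2,4,8,\quad n\ge2d.
\end{equation}
The largest of these ratios is $3/5$, attained only by the Cayley plane $\OP^2$.
Gu and Xu \cite{GX} conjectured that a compact manifold with $R_0>\frac35K_{\max}$
is diffeomorphic to a spherical space form. For general metrics this fails, as
$S^{n-1}\times S^1$ shows when $n\ge6$; see also \cite[\S3]{LMP2}. The Einstein
form of the conjecture is the following (cf.\ \cite{GX,XG}).

\begin{conjecture}\label{conj:main}
A compact Einstein manifold of dimension $n\ge4$ with $R_0>\frac35K_{\max}$ is
isometric to a spherical space form.
\end{conjecture}

In dimension four, Conjecture~\ref{conj:main} follows from the classification of
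Costa \cite{Costa} under $K\le2R_0$, a bound later relaxed by Zhang \cite{Zhang} and
by Cao and Tran \cite{CT}. Positively curved Einstein four-manifolds were classified
under topological assumptions by Cheng \cite{Cheng} and by Gursky and Malchiodi
\cite{GM}, and without such assumptions in the preprint \cite{OAI}. These arguments
are specific to dimension four.

In general dimension, the closest earlier result is that of Xu and Gu \cite{XG}.
They obtained the conclusion under $R_0>\sigma_nK_{\max}$, for explicit constants
$\sigma_n$ which tend to $1$ as $n\to\infty$. Related rigidity theorems assume a
nonnegative curvature operator \cite{Tachibana} or nonnegative isotropic curvature
\cite{Brendle}. For general metrics, Li, Matinpour and Petersen \cite{LMP1,LMP2}
recently proved vanishing theorems for Betti numbers under lower or upper bounds for
$K$ in terms of $R_0$.

We prove Conjecture~\ref{conj:main} in all dimensions, together with its borderline
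case.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$, $n\ge4$, be a complete Einstein manifold with positive scalar
curvature. If
\[
R_0\ge\tfrac35K_{\max},
\]
then either $(M,g)$ has constant sectional curvature, or $n=16$ and $(M,g)$ is
homothetic to $\OP^2$ with its symmetric metric.
\end{theorem}

\begin{remark}
Since $K_{\max}\ge R_0$, the strict inequality in Conjecture~\ref{conj:main} forces
$R_0>0$, and it excludes $\OP^2$. Thus Theorem~\ref{thm:main} implies the conjecture,
and $3/5$ is the best constant independent of $n$. We do not claim that it is the
best constant in any fixed dimension $n\ne16$.
\end{remark}

A metric has harmonic curvature if its curvature tensor is divergence free. Every
Einstein metric has this property, and the theorem extends to this larger class.

\begin{corollary}\label{cor:main}
Let $(M^n,g)$, $n\ge4$, be complete with harmonic curvature. If $K\le1$ and
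$\Ric\ge\frac35(n-1)g$, then $(M,g)$ has constant sectional curvature or is
homothetic to $\OP^2$.
\end{corollary}

\textbf{Strategy of the proof.}
Our starting point is the idea behind Cheng's volume estimate
\cite[Proposition~3.1]{Cheng}. If the eigenvalues of a symmetric operator $S$ lie in
$[c,b]$, then $S$ satisfies the \emph{chord inequality}
\begin{equation}\label{eq:chord}
S^2\le(b+c)S-bc\,\Id.
\end{equation}
This replaces a quadratic term by a linear one, which can be combined with the
Einstein condition. Cheng applies it to the shape operator in the Riccati equation.
We apply it to the quadratic term in the elliptic equation for the curvature.

Normalize so that $R_0=3/2$ and $K\le5/2$. At a plane of least curvature, a
two-operator form of \eqref{eq:chord} and the maximum principle give an explicit
positive lower bound for $K$ (Proposition~\ref{prop:lower}). For earlier uses of the
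maximum principle in this way, see \cite{Berger,Brendle,Zhang}. When $n\le16$, the
bound gives quarter pinching.

The main difficulty is the range $n\ge17$, where the pinching so obtained is below
$1/4$ and decreases to $3/25$. There we study the fourth moment of the Jacobi operator
of the Weyl tensor $W$. We compute it exactly, bound it from below using spherical
harmonics, and bound it from above using \eqref{eq:chord}. For $17\le n\le24$, this
and the Bochner formula force $W=0$. For $n\ge25$ we also apply \eqref{eq:chord} to
the action of $W$ on symmetric two-tensors, and use an integral estimate for the
commutator of second derivatives of $W$.

\textbf{Organization.}
Section~\ref{sec:prelim} contains the cited results and the algebra of Weyl tensors.
The curvature estimates are proved in Section~\ref{sec:estimates}, and
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:proof}.

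\section{Preliminaries}\label{sec:prelim}

\subsection{The curvature equation and some known results}
We work in orthonormal frames, with $R_{ijij}=K(e_i,e_j)$. The symbols $|\cdot|$ and
$\langle\cdot,\cdot\rangle$ denote sums over all components. Put
$I_{ijkl}=g_{ik}g_{jl}-g_{il}g_{jk}$, and for an algebraic curvature tensor $S$ put
\[
Q(S)_{ijkl}=\sum_{p,q}\bigl(S_{ijpq}S_{klpq}+2S_{ipkq}S_{jplq}-2S_{iplq}S_{jpkq}\bigr).
\]
Direct expansion gives, for every orthonormal pair $e_1,e_2$,
\begin{equation}\label{eq:shift}
Q(S+tI)_{1212}=Q(S)_{1212}+2t\bigl(\Ric(S)_{11}+\Ric(S)_{22}\bigr)+2(n-1)t^2.
\end{equation}
If $g$ has harmonic curvature, then $\Ric$ is a Codazzi tensor with constant trace,
and Hamilton's formula \cite[Lemma~7.2]{Hamilton} reads
\begin{equation}\label{eq:DeltaR}
(\Delta R+Q(R))_{ijkl}=\sum_p(\Ric_{ip}R_{pjkl}+\Ric_{jp}R_{ipkl}).
\end{equation}
In particular, if $\Ric=\frac32(n-1)g$, then $R=\frac32I+W$ and
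\begin{equation}\label{eq:DeltaW}
\Delta W+Q(W)=3(n-1)W.
\end{equation}

We use the following three results.
\begin{itemize}
\item[(a)] (Brendle \cite{Brendle}.) A compact Einstein manifold of dimension $n\ge4$
with nonnegative isotropic curvature is locally symmetric. By Berger's inequality
$|R_{1234}|\le\frac23(K_{\max}-K_{\min})$, this applies when $0<c\le K\le4c$.
\item[(b)] (Berger; see \cite[Theorem~16.9]{Besse}.) On a compact manifold with $K>0$,
a Codazzi tensor with constant trace is a constant multiple of $g$.
\item[(c)] (Calder\'on \cite{Calderon}.) A nonnegative biquadratic form on
$\R^2\times\R^m$ is a sum of squares of bilinear forms.
\end{itemize}

\subsection{Some algebra of Weyl tensors}
We identify a four-tensor $L$ with the operator $(Lx)_{ab}=\sum L_{abcd}x_{cd}$ on
$\R^n\otimes\R^n=S^2\oplus\Lambda^2$, and we put $(\Gamma L)_{abcd}=L_{acbd}$.
An algebraic curvature tensor $S$ defines the self-adjoint operators
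\[
(A_S)_{abcd}=\tfrac12S_{abcd},\qquad (B_S)_{abcd}=\tfrac12(S_{acbd}+S_{adbc}),
\]
supported on $\Lambda^2$ and $S^2$, respectively. The Bianchi identity gives
$(A_S+B_S)_{abcd}=S_{acbd}$, whence
\begin{equation}\label{eq:Gamma}
\Gamma A_S=\tfrac12(A_S+B_S),\qquad \Gamma B_S=\tfrac12(3A_S-B_S).
\end{equation}
On curvature tensors it is convenient to use the inner product
\[
(S,S'):=\tr B_SB_{S'}=3\tr A_SA_{S'}=\tfrac34\langle S,S'\rangle,
\qquad \|S\|^2:=(S,S).
\]

Let $W$ be an algebraic Weyl tensor, and write $A=A_W$ and $B=B_W$. There are
orthogonal decompositions
\[
B^2=\Sigma+B_U,\qquad A^2=\Pi+A_V,
\]
where $\Sigma$ is totally symmetric, $\Pi$ is a four-form, and $U,V$ are curvature
tensors. Note that $\Gamma\Sigma=\Sigma$ and $\Gamma\Pi=-\Pi$. Set
\begin{gather*}
H_{ab}=\sum_p(B^2)_{apbp}=3\sum_p(A^2)_{apbp}=\tfrac34\sum_{i,j,k}W_{aijk}W_{bijk},\\
N=\tr H=\|W\|^2,\qquad \rho=|H|^2,\\
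P=U+V,\qquad D=9V-U=9P-10U,\qquad \delta=(D,W).
\end{gather*}
Then $(U,W)=\tr B^3$ and $(V,W)=3\tr A^3$, so
\begin{equation}\label{eq:cubic}
\langle Q(W),W\rangle=8\tr A^3+4\tr(A+B)^3=4(P,W).
\end{equation}

Since $Bg=0$, taking traces gives $\Sigma g=\frac23H$ and
$\Ric(V)=-\Ric(U)=\frac23H$. In particular, $P$ is a Weyl tensor. Let
$\Sigma_0,U_0,D_0$ be the totally trace-free parts of $\Sigma,U,D$, and write
$\rho=\rho_1+\rho_2$ with $\rho_1=N^2/n$ and $\rho_2\ge0$. The usual trace
decompositions of symmetric four-tensors and of curvature tensors give
\begin{equation}\label{eq:traces}
|\Sigma|^2=|\Sigma_0|^2+\sigma,\qquad \|U\|^2=\|U_0\|^2+\Theta,\qquad
\|D\|^2=\|D_0\|^2+100\,\Theta,
\end{equation}
where
\[
\sigma=\frac{4\rho_1}{3(n+2)}+\frac{8\rho_2}{3(n+4)},\qquad
\Theta=\frac{2\rho_1}{3(n-1)}+\frac{4\rho_2}{3(n-2)}.
\]

\subsection{Moments of the Jacobi operator}
The Jacobi operator of $W$ is the symmetric matrix $W_v=B(v\otimes v)$. It is
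trace free and satisfies $W_vv=0$. Let $\E$ denote expectation for a standard
Gaussian vector $v\in\R^n$. If $p$ is homogeneous of degree $2k$, then $\E p$ is
$n(n+2)\cdots(n+2k-2)$ times the mean of $p$ on the unit sphere, and
$\E(|v|^2p)=(n+2k)\E p$. The second and third moments below are classical;
compare \cite{GV}.

\begin{lemma}\label{lem:moments}
We have $\E W_v=0$, $\E W_v^2=2H$ and $\E\tr W_v^3=\delta$. The fourth moment
$\cM:=\E\tr W_v^4$ satisfies
\begin{gather}
\cM=8\rho+7|\Sigma|^2+\tfrac7{10}\|D\|^2-\tfrac{27}{10}\|P\|^2-81|\Pi|^2,
\label{eq:M-exact}\\
\frac{n+4}{n+6}\,\cM\ge\frac{4n}{n+2}\,\rho+2|\Sigma|^2+\frac12\|D\|^2
+\frac{12(3n+14)}{(n-2)(n+6)}|\Sigma_0|^2.\label{eq:M-lower}
\end{gather}
\end{lemma}

\begin{proof}
Write $B=\sum b_ih_i\otimes h_i$, with orthonormal trace-free symmetric matrices
$h_i$. Then $H=\sum b_i^2h_i^2$ and $W_v=\sum b_i\xi_ih_i$, where $\xi_i=h_i(v,v)$.
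Put $t_{ij\cdots}=\tr(h_ih_j\cdots)$. Wick's formula gives $\E\xi_i=0$,
$\E\xi_i\xi_j=2t_{ij}$, $\E\xi_i\xi_j\xi_k=8t_{ijk}$, and
\[
\E\xi_i\xi_j\xi_k\xi_l=4(t_{ij}t_{kl}+t_{il}t_{jk}+t_{ik}t_{jl})
+16(t_{ijkl}+t_{ijlk}+t_{ikjl}).
\]
The first two moments follow. Since $(\Gamma B)x=\sum b_ih_ixh_i$, the third is
$8\tr(\Gamma B)^3=27\tr A^3-\tr B^3=\delta$.

For the fourth moment, consider
\[
\Psi=\sum b_ib_j(h_ih_j)\otimes(h_ih_j)=\Gamma\bigl((\Gamma B)^2\bigr)
=\tfrac14\Gamma(B^2+9A^2).
\]
By \eqref{eq:Gamma}, its blocks $\Psi_+$ on $S^2$ and $\Psi_-$ on $\Lambda^2$ are
given by
\[
4\Psi_+=G:=\Sigma+\tfrac12B_D,\qquad 4\Psi_-=\tfrac32A_{U+3V}-9\Pi.
\]
Summing with the weights $b_ib_jb_kb_l$, the terms $t_{ijkl}^2$ give
$|\Psi_+|^2+|\Psi_-|^2$. The terms $t_{ijkl}t_{ijlk}$ and $t_{ijkl}t_{ikjl}$ each give
$|\Psi_+|^2-|\Psi_-|^2$. Hence
\begin{align*}
\cM&=8\rho+4\langle B^2,\Gamma(B^2)\rangle+48|\Psi_+|^2-16|\Psi_-|^2\\
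&=8\rho+7|\Sigma|^2-2\|U\|^2+\tfrac34\|D\|^2-\tfrac34\|U+3V\|^2-81|\Pi|^2.
\end{align*}
The terms in $U,V$ add up to
$54\|V\|^2-18(U,V)-2\|U\|^2=\frac7{10}\|D\|^2-\frac{27}{10}\|P\|^2$.
This proves \eqref{eq:M-exact}.

Next write $F(v):=W_v^2=F_4+|v|^2F_2+|v|^4F_0$, where the entries of $F_k$ are
harmonic and homogeneous of degree $k$. We have
$\frac12\Delta F=4\Psi(v\otimes v)=G(v\otimes v)$ and $Gg=4H$. Therefore
\[
(n+4)F_2=G\Bigl(v\otimes v-\frac{|v|^2}{n}g\Bigr),\qquad F_0=\frac{2H}{n(n+2)}.
\]
By orthogonality of spherical harmonics,
\begin{equation}\label{eq:harmonics}
\begin{split}
\cM&=\E|F_4|^2+\frac{n+6}{n+4}\Bigl(2|G|^2-\frac{32\rho}{n}\Bigr)
+\frac{4(n+4)(n+6)}{n(n+2)}\rho\\
&=\E|F_4|^2+\frac{n+6}{n+4}\Bigl(2|\Sigma|^2+\frac12\|D\|^2+\frac{4n}{n+2}\rho\Bigr).
\end{split}
\end{equation}

Let $f=\Sigma_0(v,v,v,v)$ be the harmonic part of $\tr F=\Sigma(v,v,v,v)$. Then
$\E f^2=24|\Sigma_0|^2$ and $\E|\nabla f|^2=4\E f^2$. The matrix
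\[
L=4fg-v\otimes\nabla f-\nabla f\otimes v+\frac2{n+4}|v|^2\nabla^2f
\]
has harmonic quartic entries, so it is orthogonal to $|v|^2\nabla^2f$. Moreover,
$\tr L=4(n-2)f$ and $Lv=-\frac{n-2}{n+4}|v|^2\nabla f$. Thus
\[
\E|L|^2=4\E(f\tr L)-2\E\langle Lv,\nabla f\rangle
=\frac{8(n-2)(3n+14)}{n+4}\,\E f^2.
\]
Since $Fv=0$ and
$(n+4)\E\langle F_2,\nabla^2f\rangle=24\langle G,\Sigma_0\rangle=\E f^2$, we also have
\[
\E\langle F_4,L\rangle=\E\langle F,L\rangle
=\Bigl(4+\frac{2(n+6)}{n+4}\Bigr)\E f^2=\frac{2(3n+14)}{n+4}\,\E f^2.
\]
The Cauchy--Schwarz inequality gives
$\E|F_4|^2\ge\frac{12(3n+14)}{(n-2)(n+4)}|\Sigma_0|^2$, and \eqref{eq:M-lower}
follows from \eqref{eq:harmonics}.
\end{proof}

\section{The curvature estimates}\label{sec:estimates}

\subsection{A lower bound for the sectional curvature}
Suppose that $K\le\frac52$ and $\Ric\ge\frac32(n-1)g$. Summing sectional curvatures
only gives $K\ge\frac72-n$. The curvature equation gives a positive lower bound. Put
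\[
s_n=\frac78\quad(4\le n\le16),\qquad s_n=\frac65-\frac{13}{2(n+4)}\quad(n\ge16).
\]

\begin{proposition}\label{prop:lower}
Let $(M^n,g)$ be compact with harmonic curvature, $K\le\frac52$ and
$\Ric\ge\frac32(n-1)g$. Then $K\ge\frac32-s_n>0$.
\end{proposition}

\begin{proof}
The tensor $T=\frac52I-R$ has nonnegative sectional curvature and
$\Ric(T)\le(n-1)g$. Let $\kappa$ be its largest sectional curvature on $M$, attained
on an orthonormal pair $e_1,e_2$. The first variation gives $T_{121p}=T_{122p}=0$
for $p\ge3$. On $\{e_1,e_2\}^\perp$ define
\[
(T_1)_{pq}=T_{1p1q},\qquad (T_2)_{pq}=T_{2p2q},\qquad (C+J)_{pq}=T_{1p2q},
\]
with $C$ symmetric and $J$ skew. The Bianchi identity gives $T_{12pq}=2J_{pq}$. Put
\[
\tau=\tfrac12\tr(T_1+T_2),\qquad a=\tfrac12|T_1+T_2|,\qquad
d=\langle T_1,T_2\rangle-|C|^2.
\]
The definition of $Q$ then gives
\begin{equation}\label{eq:QT}
Q(T)_{1212}=2\kappa^2+6|J|^2+2d.
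\end{equation}

Apply (c) to the form $T(u,x,u,x)$, with $u\in\operatorname{span}\{e_1,e_2\}$ and
$x\perp e_1,e_2$. This yields a skew matrix $\Omega$ for which the first inequality
below holds. The second is the second variation inequality for the planes spanned by
$e_1-tx$ and $e_2+ty$, written as a form in $(y,x)$:
\[
\cT=\begin{pmatrix}T_1&C+\Omega\\C-\Omega&T_2\end{pmatrix}\ge0,\qquad
\cT'=\begin{pmatrix}T_1&C+3J\\C-3J&T_2\end{pmatrix}\le\kappa\,\Id.
\]
The chord inequality now takes the form $\tr\cT\cT'\le\kappa\tr\cT$, that is,
\begin{equation}\label{eq:two-chord}
2a^2-d+3\langle\Omega,J\rangle\le\kappa\tau.
\end{equation}

To control $\Omega$, put $Z=C+\Omega$ and pair $\cT$ with the nonnegative matrices
\[
\begin{pmatrix}T_2&\pm Z^t\\ \pm Z&T_1\end{pmatrix},\qquad
\begin{pmatrix}T_1&-Z\\-Z^t&T_2\end{pmatrix}.
\]
We obtain $\bigl||C|^2-|\Omega|^2\bigr|\le\langle T_1,T_2\rangle$ and
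$|C|^2+|\Omega|^2\le\frac12(|T_1|^2+|T_2|^2)$. Hence $d\ge-|\Omega|^2$ and
$|\Omega|\le a$. With \eqref{eq:QT} and \eqref{eq:two-chord}, this gives
\begin{equation}\label{eq:QT-lower}
\begin{split}
Q(T)_{1212}-2\kappa^2+\tfrac43\kappa\tau
&\ge6|J|^2+4\langle\Omega,J\rangle+\tfrac23d+\tfrac83a^2\\
&\ge\tfrac83a^2-\tfrac43|\Omega|^2\ge\tfrac43a^2\ge\frac{4\tau^2}{3(n-2)}.
\end{split}
\end{equation}

Let $\mu=\tau+\kappa=\frac12(\Ric(T)_{11}+\Ric(T)_{22})\le n-1$. Our plane minimizes
$K$ over $M$, so $(\Delta R)_{1212}\ge0$. By \eqref{eq:shift} and \eqref{eq:DeltaR},
\[
Q(T)_{1212}-10\mu+\tfrac{25}2(n-1)=Q(R)_{1212}
\le\bigl(5(n-1)-2\mu\bigr)\bigl(\tfrac52-\kappa\bigr).
\]
Combining this with \eqref{eq:QT-lower}, we find
\[
2\kappa^2-\tfrac43\kappa(\mu-\kappa)+\frac{4(\mu-\kappa)^2}{3(n-2)}
+5(n-1)\kappa-2\mu\kappa-5\mu\le0.
\]
The left side is decreasing in $\mu$ for $\mu\le n-1$, so we may replace $\mu$ by
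$n-1$. With $\kappa=1+s$, so that $\min K=\frac32-s$, the inequality becomes
\[
\phi_n(s):=\frac{(1+s)^2}{n-1}+\frac56s+\frac{2s^2}{3(n-2)}\le1.
\]

Since $\phi_n$ is increasing on $[0,\infty)$, it remains to check that
$\phi_n(s_n)\ge1$. For $n\le16$ we have $\phi_n(\frac78)\ge\phi_{16}(\frac78)=1$.
For $n\ge16$,
\[
100(n+4)^2\bigl(\phi_n(s_n)-1\bigr)
=\frac{115n-2252}{3}+\frac{2025}{n-1}+\frac{98}{3(n-2)}.
\]
The right side vanishes at $n=16$ and increases from there.
\end{proof}

\subsection{Estimates for the Weyl tensor}
For the rest of this section, $(M^n,g)$ is compact and
\begin{equation}\label{eq:standing}
n\ge17,\qquad \Ric=\tfrac32(n-1)g,\qquad K\le\tfrac52.
\end{equation}
By Proposition~\ref{prop:lower}, the sectional curvatures of $W$ lie in $[-s_n,1]$.
Put $\cE=(P,W)-(n-1)N$. By \eqref{eq:DeltaW} and \eqref{eq:cubic},
\begin{equation}\label{eq:Bochner}
4\int_M\cE=\int_M|\nabla W|^2\ge0.
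\end{equation}

\begin{lemma}\label{lem:chord}
For every $s\ge s_n$, we have at each point
\begin{gather}
\cM\le(n+6)\bigl(2s(n+4)N+(1-s)\delta\bigr),\label{eq:M-upper}\\
H\le\tfrac35(n-1)^2g,\label{eq:H}\\
\frac{2(n+4)}{n+2}\,\rho\le(n-1)\Bigl((n+4)N-\frac\delta2\Bigr).\label{eq:rho-point}
\end{gather}
\end{lemma}

\begin{proof}
For a unit vector $v$, let $I_v$ be the projection onto $v^\perp$. Then
$-sI_v\le W_v\le I_v$, so \eqref{eq:chord} gives
\[
W_v^2\le(1-s)W_v+sI_v.
\]
Pairing with $W_v^2$ and averaging over the sphere proves \eqref{eq:M-upper}.
Averaging the inequality itself with $s=s_n$ gives $H\le\frac12s_n(n-1)(n+2)g$.
This implies \eqref{eq:H}, because $s_n(n+2)\le\frac65(n-1)$.

For a fixed symmetric matrix $X$, we have $\tr\bigl((W_v+X)^2(I_v-W_v)\bigr)\ge0$.
Averaging and multiplying by $n(n+2)$ gives
\[
2N-\frac{\delta}{n+4}-4\langle X,H\rangle+(n-1)(n+2)|X|^2\ge0.
\]
The choice $X=2H/((n-1)(n+2))$ proves \eqref{eq:rho-point}.
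\end{proof}

Next we pinch the eigenvalues of $B$. The upper bound is Fujitani's argument
\cite{Fujitani}. For averaging estimates on two-forms similar to the one used for
$A$, see \cite{LMP1}.

\begin{lemma}\label{lem:eigen}
We have $A\le\frac{n+2}3$ and $-\frac{n-2}2\le B\le n-2$. Consequently,
\begin{equation}\label{eq:B4}
\tr B^4\le\tfrac12(n-2)\tr B^3+\tfrac12(n-2)^2N.
\end{equation}
\end{lemma}

\begin{proof}
The tensor $T=I-W$ has nonnegative sectional curvature and $\Ric(T)=(n-1)g$. If $h$
is symmetric and trace free, with eigenvalues $h_i$, then in an eigenbasis
\[
0\le\tfrac12\sum T_{ijij}(h_i+h_j)^2=(n-2)|h|^2-\langle Bh,h\rangle.
\]
If $\omega$ is skew, Wick's formula gives
\[
0\le\E\,T(v,\omega v,v,\omega v)=(n-1)|\omega|^2+3\langle A_T\omega,\omega\rangle
=(n+2)|\omega|^2-3\langle A\omega,\omega\rangle.
\]
This proves the two upper bounds.

Let $-\beta\le0$ be the least eigenvalue of $B$ on $M$, with unit eigenvector $h$. At
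that point $\langle B_{\Delta W}h,h\rangle\ge0$, so \eqref{eq:DeltaW} gives
$\langle B_{Q(W)}h,h\rangle\le-3(n-1)\beta$. Diagonalize $h$. Using
$W_{ijpq}=W_{ipjq}-W_{iqjp}$, we compute
\[
\langle B_{Q(W)}h,h\rangle=\sum Q(W)_{ijij}h_ih_j
=2\beta^2+2\sum W_{ijkl}^2(h_ih_j-h_ih_k).
\]
By the symmetries of $W_{ijkl}^2$,
\[
\sum W_{ijkl}^2(h_i^2+h_ih_j-h_ih_k)
=\sum W_{ijkl}^2\Bigl(\tfrac18(h_i+h_j-h_k-h_l)^2+\tfrac14(h_i+h_j)^2\Bigr)\ge0.
\]
Thus \eqref{eq:H} yields
\[
2\beta^2+3(n-1)\beta\le\tfrac83\sum H_{ii}h_i^2\le\tfrac85(n-1)^2<2(n-2)^2,
\]
and so $\beta<\frac{n-2}2$. Finally, \eqref{eq:B4} is the chord inequality for $B$,
paired with $B^2$.
\end{proof}

The last estimate uses an integration by parts in the style of Lichnerowicz
\cite{Lich}.

\begin{lemma}\label{lem:commutator}
We have
\begin{equation}\label{eq:rho-int}
\int_M\rho\le\int_M\Bigl(\tfrac94(V,P)+\tfrac{27}8(n-1)N+\tfrac92(n-2)\cE\Bigr).
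\end{equation}
\end{lemma}

\begin{proof}
A skew matrix $\omega$ acts on $W$ by
$(\omega\cdot W)_{ijkl}=\sum_p\omega_{ip}W_{pjkl}+\cdots$, with one term for each
slot. In $|\omega\cdot W|^2$, each of the four diagonal terms equals
$\frac43\langle\omega^t\omega,H\rangle$. Each of the four cross terms from the slots
$\{1,2\}$ or $\{3,4\}$ equals $-4\langle\Gamma(A^2)\omega,\omega\rangle$. Each of the
other eight equals $-\langle\Gamma(A^2+B^2)\omega,\omega\rangle$. By \eqref{eq:Gamma},
\[
|\omega\cdot W|^2=\tfrac{16}3\langle\omega^t\omega,H\rangle
-12\langle(A_P-2\Pi)\omega,\omega\rangle.
\]
Let $R_{ab}$ be the matrix $(R_{abip})_{i,p}$. Since $R=\frac32I+W$,
\[
\sum_{a,b}R_{ab}^tR_{ab}=\tfrac43H+\tfrac92(n-1)g,\qquad
\sum_{a,b}R_{ab}\otimes R_{ab}=4A^2+12A+9\,\Id_{\Lambda^2}.
\]
As $A_P$ and $\Pi$ have trace zero, it follows that
\begin{equation}\label{eq:RW}
\sum_{a,b}|R_{ab}\cdot W|^2=\tfrac{64}9\rho-16(V,P)+96|\Pi|^2-24(n-1)N-48\cE.
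\end{equation}

On the other hand, $R_{ab}\cdot W=\nabla_a\nabla_bW-\nabla_b\nabla_aW$, and $R$ is
divergence free. Integrating by parts and summing over all indices,
\[
\int_M\sum|R_{ab}\cdot W|^2=-2\int_M\sum\langle R_{ab}\cdot\nabla_aW,\nabla_bW\rangle
=8\int_M\sum R_{abpi}\nabla_aW_{pjkl}\nabla_bW_{ijkl}.
\]
For fixed $j,k,l$, the last integrand is $\langle(A_R+B_R)x,x\rangle$, where
$x_{ap}=\nabla_aW_{pjkl}$ is trace free. By Lemma~\ref{lem:eigen}, we have
$B_R=B-\frac32\le n-\frac72$ on trace-free symmetric tensors and
$A_R=A+\frac32\le n-\frac72$ on $\Lambda^2$. Hence \eqref{eq:Bochner} gives
\[
\int_M\sum|R_{ab}\cdot W|^2\le32\bigl(n-\tfrac72\bigr)\int_M\cE.
\]
Together with \eqref{eq:RW}, this proves \eqref{eq:rho-int}.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Myers' theorem, $M$ is compact. Rescale so that $R_0=\frac32$ and $K\le\frac52$.

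\subsection*{Case 1: $4\le n\le16$}
Proposition~\ref{prop:lower} gives $\frac58\le K\le\frac52$. By (a), the universal
cover of $M$ is a compact symmetric space of rank one. By \eqref{eq:models}, it is a
round sphere or $\OP^2$. Every isometry of $\OP^2$ has Lefschetz number $1$ or $3$,
and hence has a fixed point. So $\OP^2$ has no nontrivial quotients, and this case
is complete.

\medskip
From now on \eqref{eq:standing} holds, and we show that $W=0$. Let $s\ge s_n$ and
$\theta\ge\frac{n+6}{n+4}$. Multiply \eqref{eq:M-lower} by $\theta$, subtract
\eqref{eq:M-exact}, discard $|\Pi|^2$, and bound the remaining nonnegative multiple of
$\cM$ by \eqref{eq:M-upper}. The result is
\begin{equation}\label{eq:master}
\begin{split}
\tfrac{27}{10}\|P\|^2\le{}&\bigl(\theta(n+4)-n-6\bigr)\bigl(2s(n+4)N+(1-s)\delta\bigr)
+\Bigl(8-\frac{4n\theta}{n+2}\Bigr)\rho\\
&+(7-2\theta)|\Sigma|^2-\frac{12\theta(3n+14)}{(n-2)(n+6)}|\Sigma_0|^2
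-\Bigl(\frac\theta2-\frac7{10}\Bigr)\|D\|^2.
\end{split}
\end{equation}

\subsection*{Case 2: $17\le n\le24$}
Take $s=s_n$ and $\theta=2-15/(n+4)^2\in(1.9,2)$, and insert \eqref{eq:traces} into
\eqref{eq:master}. The coefficient of $\rho_1$ is
\[
8-\frac{4n\theta}{n+2}+\frac{4(7-2\theta)}{3(n+2)}-\frac{100\theta-140}{3(n-1)}
=\frac{4\bigl(2n^2+16n+17-\theta(n+4)^2\bigr)}{(n+2)(n-1)}=0.
\]
The coefficient of $\rho_2$ is therefore
\[
\frac{4n(7-2\theta)}{3(n+2)(n+4)}-\frac{n(100\theta-140)}{3(n-1)(n-2)}<0.
\]
The coefficient of $|\Sigma_0|^2$ is
\[
7-\frac{2\theta(n+4)(n+18)}{(n-2)(n+6)}
=\frac{3(n^3-16n^2-194n-316)}{(n-2)(n+4)(n+6)},
\]
which is negative for $n\le24$. Finally,
$\frac\theta2-\frac7{10}=\frac{3(n-1)(n+9)}{10(n+4)^2}$.

At a point where $N>0$, write $\delta=2(n+4)\gamma N$. Since
$\|D_0\|^2\ge\delta^2/N$, we obtain
\begin{align*}
\tfrac{27}{10}\|P\|^2&\le2(n+7)(n-1)\bigl(s+(1-s)\gamma-\tfrac35\gamma^2\bigr)N\\
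&\le2(n+7)(n-1)\bigl(s+\tfrac5{12}(1-s)^2\bigr)N.
\end{align*}
Here $0<1-s\le\frac{23}{210}$, so $\frac5{12}(1-s)^2<\frac1{200}$. Moreover,
\[
s_n+\frac1{200}<\frac{27(n-1)}{20(n+7)},
\]
because this is equivalent to $29n^2-541n+1272>0$, which holds for $n\ge17$. Thus
$\|P\|<(n-1)\|W\|$, and so $\cE<0$ wherever $W\ne0$. Now \eqref{eq:Bochner} forces
$W\equiv0$.

\subsection*{Case 3: $n\ge25$}
Put $\eta=\frac1{n-1}\le\frac1{24}$, and choose
\[
\theta=\tfrac75,\qquad s=\tfrac65-5\eta\ge s_n,\qquad
w=\tfrac{21}5-36\eta\ge\tfrac{27}{10},\qquad c=\tfrac25+8\eta\le\tfrac{11}{15}.
\]
The term $\|D\|^2$ drops out of \eqref{eq:master}, and the coefficient of $\rho$ is
$\frac{12}5+\frac{56}{5(n+2)}$. We have
$\frac{12\theta(3n+14)}{(n-2)(n+6)}\ge36\eta$ and $\tr B^4=|\Sigma|^2+\|U\|^2$.
Hence the second line of \eqref{eq:master} is at most
\[
w|\Sigma_0|^2+\tfrac{21}5\sigma=w\bigl(\tr B^4-\|U_0\|^2\bigr)+36\eta\sigma-w\Theta.
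\]
Since $\sigma\le2\Theta$, we have
$36\eta\sigma-w\Theta\le\frac3{20}\sigma\le\frac{2\rho}{5(n+2)}$. The total
coefficient of $\rho$ is thus less than
$\frac{12}5+\frac{12}{n+2}\le\frac{2(n+4)}{n+2}+c$, and we arrive at
\begin{equation}\label{eq:large}
\begin{split}
\tfrac{27}{10}\|P\|^2+w\|U_0\|^2\le{}&\tfrac25(n-1)\bigl(2s(n+4)N+(1-s)\delta\bigr)\\
&+w\tr B^4+\frac{2(n+4)}{n+2}\rho+c\rho.
\end{split}
\end{equation}

Suppose that $W\not\equiv0$, and define
\[
x=\eta\,\frac{\int_M(U_0,W)}{\int_MN},\qquad y=\eta\,\frac{\int_M(P,W)}{\int_MN}.
\]
By Lemma~\ref{lem:eigen} and \eqref{eq:Bochner}, we have $-\frac12\le x\le1-\eta$
and $y\ge1$. Also $\eta\int_M\delta=(9y-10x)\int_MN$.

Integrate \eqref{eq:large}, and estimate its last three terms by \eqref{eq:B4},
\eqref{eq:rho-point} and \eqref{eq:rho-int}, respectively. Move the term containing
$(V,P)=\|P\|^2-(U_0,P)$ to the left side, which becomes
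\[
\int_M\Bigl(\bigl(\tfrac{27}{10}-\tfrac94c\bigr)\|P\|^2+\tfrac94c\,(U_0,P)
+w\|U_0\|^2\Bigr).
\]
This quadratic form is positive definite, since $\frac94c\le1.65$ and $w\ge2.7$.
It therefore does not increase when $P$ and $U_0$ are replaced by their $L^2$
projections onto $W$. Dividing by $(n-1)^2\int_MN$, we conclude that $\Phi(x,y)\le0$,
where
\begin{align*}
\Phi(x,y)={}&\bigl(\tfrac{27}{10}-\tfrac94c\bigr)y^2+\tfrac94cxy+wx^2
-\bigl(1+\tfrac45s\bigr)(1+5\eta)+\bigl(\tfrac1{10}+\tfrac25s\bigr)(9y-10x)\\
&-\tfrac w2(1-\eta)(1-\eta+x)-\tfrac{27}8c\eta-\tfrac92c(y-1).
\end{align*}

We show that in fact $\Phi(x,y)>0$. Since $\frac1{10}+\frac25s=0.58-2\eta$, for
$y\ge1$ and $x\ge-\frac12$ we have
\[
\partial_y\Phi=2\bigl(\tfrac{27}{10}-\tfrac94c\bigr)y+\tfrac94cx+9(0.58-2\eta)-\tfrac92c
\ge2.1-0.825+4.47-3.3>0.
\]
So it is enough to consider $y=1$. With $\ell=1-\eta-x\ge0$, expansion gives
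\[
\Phi(x,1)=(4.2-36\eta)\ell^2-(1.4-22.3\eta+54\eta^2)\ell+0.16-0.25\eta-45\eta^2.
\]
For fixed $\ell\ge0$ this is concave in $\eta$, so we need only check the endpoints
of $[0,\frac1{24}]$. At $\eta=0$ it equals $4.2\ell^2-1.4\ell+0.16$. At
$\eta=\frac1{24}$ it is at least $2.7\ell^2-0.57\ell+0.07$. Both quadratics have
negative discriminant, so $\Phi(x,y)>0$. This contradiction shows that $W\equiv0$.

In Cases 2 and 3 we therefore have $R=\frac32I$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The manifold is compact by Myers' theorem. After rescaling, $K\le\frac52$ and
$\Ric\ge\frac32(n-1)g$, so Proposition~\ref{prop:lower} gives $K>0$. The Ricci tensor
is a Codazzi tensor with constant trace, so $g$ is Einstein by (b). Since
$R_0\ge\frac32\ge\frac35K_{\max}$, Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
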